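\documentclass[12pt,twoside,final]{amsart}
\usepackage{amssymb}
\usepackage{times,a4wide}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\mP}{{\mathcal P}}
\newcommand{\mW}{{\mathcal W}}
\newcommand{\mE}{{\mathcal E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Admissible shifts and atomic spaces]{Admissible shifts in sequence
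spaces, and atomic quasi-Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an infinite dimensional quasi-Banach space, real or complex,
all of whose proper closed subspaces are finite dimensional. This solves the
atomic space problem. The space can be taken arbitrarily close to being
normable: the constant in its triangle inequality for $n$ terms may tend to
infinity as slowly as we wish. The construction has a parallel in the description
of pointwise multipliers by admissible shifts of $\log|f|$, which Hartmann
used in Hardy-Orlicz spaces. The largest admissible shift defines a
quasi-linear functional on $\ell^1$, and a sparse sum of such functionals is
fed back into the coordinates of $\ell^1$. As applications, $\ell^p$ and
$H^p$ have atomic quotients for $0<p<1$, and so has every Orlicz sequence
space with concave defining function other than $\ell^1$.
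\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $F$-space, that is, a complete metrizable topological vector
space, over $\K=\R$ or $\C$. We call $X$ {\it atomic} if it is infinite
dimensional and if, for every closed subspace $Y\subset X$,
\[
 \dim Y=\infty\quad\Longrightarrow\quad Y=X.
\]
Equivalently, every linearly independent sequence in $X$ has dense span. The
kernel of a nonzero continuous linear functional violates this condition, so
that a locally convex space is never atomic. The next class to consider is
that of quasi-Banach spaces, where the triangle inequality is replaced by
\[
 \|x+y\|\le C(\|x\|+\|y\|).
\]
It contains $\ell^p$, $L^p$ and the Hardy spaces $H^p$ for $0<p<1$. Such a
space may have trivial dual, as $L^p$ does. It may even have no operators
other than the multiples of the identity \cite{KR}. The following classical
question, known as the atomic space problem, asks whether closed subspaces
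can be just as scarce (see \cite{KPR}, \cite{Ka95}, \cite{Ka03}).

\begin{question}\label{q1}
Does there exist an atomic $F$-space? Does there exist an atomic
quasi-Banach space?
\end{question}

Two earlier results come closest, as far as we know. Reese \cite{Re}
constructed an ``almost atomic'' $F$-space. It contains finite dimensional
subspaces $V_n$, with $\dim V_n\to\infty$, such that any sequence
$x_n\in V_n$ with infinitely many nonzero terms has dense span. Kalton
\cite{Ka95} solved the basic sequence problem by constructing a quasi-Banach
space in which all closed infinite dimensional subspaces contain one fixed
line. The quotient of his space by this line is $\ell^1$, so the space still
has many closed subspaces.

We will answer both parts of Question \ref{q1} affirmatively. Given any
nondecreasing unbounded function $\gamma:[0,\infty)\to[1,\infty)$,
{\bf Theorem \ref{main}} provides an atomic quasi-Banach space in which
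\begin{equation}\label{galb}
 \|x_1+\dots+x_n\|\le C\gamma(\log n)\,(\|x_1\|+\dots+\|x_n\|).
\end{equation}
For bounded $\gamma$ this inequality makes the space normable, so the
condition on $\gamma$ is sharp. {\bf Corollary \ref{cororlicz}} shows that
$\ell^1$ is the only Orlicz sequence space with concave defining function
which has no atomic quotient, and {\bf Corollary \ref{corhardy}} gives atomic
quotients of $H^p$, $0<p<1$.

Our construction has a parallel in Hartmann's work \cite{Ha} on Hardy-Orlicz
spaces with defining function $\vp\circ\log$. There, multiplication by $g$ is
read as a shift of $\log|f|$ by $\log|g|$. Multipliers are found by asking
which shifts are {\it admissible}, in the sense that they cost only a
constant: $\vp(t+\gamma(t))\le c\vp(t)$. Hartmann shows that spaces very
close to the classical ones have unbounded admissible shifts, while a
defining function with sparse bursts of growth allows only bounded ones. We
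will use the size of the largest admissible shift as a functional, and we
will arrange for both kinds of behaviour to occur in a single vector. The
shift will be large on its positive part and bounded on its negative part
({\bf Proposition \ref{burst}}). The resulting functionals are then added at
sparse scales, below a prescribed $\gamma$. We borrow the term ``admissible'',
and the aim of staying very close to the classical spaces, from
\cite{Ha}, but none of its theorems is needed.

Several other ingredients have to be credited. Quasi-linear functionals on
$\ell^1$ go back to Ribe \cite{Ri} and Kalton \cite{Ka78}. Our shift
functional is a difference of two entropy functions, as used in \cite{OS} and
\cite{Ka95}. The device of playing the positive part of a vector against its
negative part is Kalton's, and Proposition \ref{burst} is a bounded, finite
version of the main step of \cite{Ka95}. Its proof uses a coding of
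Maurey-Rosenthal type \cite{MR} and the solution of the distortion problem by
Odell and Schlumprecht \cite{OS}. The latter is the only deep result on which
the main theorem depends.

The step from one line to the whole space is the following. Kalton's
functional takes its values in an extra coordinate adjoined to $\ell^1$. We
let infinitely many functionals take their values in the coordinates of
$\ell^1$ itself, in a triangular way. {\bf Proposition \ref{quasinorm}} shows
that this self-referential definition still gives a quasi-norm. A choice of
signs then keeps the functionals from interfering with each other, and every
coordinate vector is forced into every closed infinite dimensional subspace.

Section \ref{S2} collects the facts we need on quasi-linear maps and states
the theorem of Odell and Schlumprecht. Admissible shifts are estimated in
Section \ref{S3}. We define the space in Section \ref{S4} and determine its
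closed subspaces in Section \ref{S5}. Section \ref{S6} discusses optimality
and gives the applications.

We end with some notation. Let $c_{00}$ be the space of finitely supported
scalar sequences indexed by $\N=\{1,2,\dots\}$, let $(e_n)_n$ be its unit
vectors, and let $c_{00}^+$ be its cone of nonnegative elements. Set
$\mP=\{u\in c_{00}^+:\|u\|_1=1\}$. Products, moduli, square roots and the
relation $\le$ are understood coordinatewise, and $\chi_S$ is the indicator
of $S$. We write $u\prec v$ if $\max\supp u<\min\supp v$. A {\it block
sequence} is a sequence of nonzero vectors $u_1\prec u_2\prec\cdots$.

\section{Quasi-Banach spaces and quasi-linear maps}\label{S2}

By the Aoki-Rolewicz theorem, every quasi-norm is equivalent to a $p$-norm
for some $p\in(0,1]$, that is, to a quasi-norm satisfying
$\|x+y\|^p\le\|x\|^p+\|y\|^p$ (see \cite{KPR}). Completions will be taken
with respect to such a $p$-norm.

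For a map $F$ from $c_{00}$ to a normed space, set
\[
 \Delta F(y_1,\dots,y_n)=F\Big(\sum_{i=1}^n y_i\Big)-\sum_{i=1}^nF(y_i).
\]

\begin{definition}
The map $F$ is {\it $\kappa$-quasi-linear} if $F(\lambda y)=\lambda F(y)$ for
all $\lambda\in\K$, and
\[
 \|\Delta F(y,y')\|\le\kappa(\|y\|_1+\|y'\|_1),\quad y,y'\in c_{00}.
\]
\end{definition}

The estimates in the next lemma are of a kind familiar from Kalton's work on
the three space problem \cite{Ka78}, \cite{Ka81}.

\begin{lemma}\label{sums}
Let $F$ be $\kappa$-quasi-linear, let $y_1,\dots,y_n\in c_{00}$, and set
$m=\sum_i\|y_i\|_1$.
\begin{itemize}
\item[(a)] $\|\Delta F(y_1,\dots,y_n)\|\le\kappa\sum_i i\|y_i\|_1$.
\item[(b)] $\|\Delta F(y_1,\dots,y_n)\|\le3\kappa m\log n$.
\item[(c)] If $F$ takes its values in an inner product space, and the
$\eps_i$ are independent symmetric random signs, then
\[
 \big(\E\|\Delta F(\eps_1y_1,\dots,\eps_ny_n)\|^2\big)^{1/2}\le7\kappa m.
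\]
\end{itemize}
\end{lemma}

\begin{proof}
For (a), write
$\Delta F(y_1,\dots,y_n)=\sum_{r<n}\Delta F(y_r,y_{r+1}+\dots+y_n)$.
For (b), add the vectors in pairs, then add the results in pairs, and so on.
There are $\lceil\log_2n\rceil\le3\log n$ rounds, and each costs at most
$\kappa m$.

We prove (c) by induction, the case of at most one vector being trivial.
Choose $r$ such that $\sum_{i<r}\|y_i\|_1$ and $\sum_{i>r}\|y_i\|_1$ are both
at most $m/2$. Then
\[
 \Delta F\big((\eps_iy_i)_i\big)
 =\Delta F\big((\eps_iy_i)_{i<r}\big)+\Delta F\big((\eps_iy_i)_{i>r}\big)
 +\Delta F\Big(\sum_{i<r}\eps_iy_i,\ \eps_ry_r,\ \sum_{i>r}\eps_iy_i\Big).
\]
The last term has norm at most $2\kappa m$. The first two are independent,
and they have mean zero because $F$ is odd. Hence they are orthogonal in
$L^2$. This gives the bound
$\sqrt2\cdot7\kappa m/2+2\kappa m\le7\kappa m$.
\end{proof}

\subsection{Almost orthogonal sets}

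The following result is proved in \cite[Section 3]{OS}; see also
\cite[Chapter 13]{BL}.

\begin{theorem*}[Odell-Schlumprecht]
For every $\eps>0$ there are subsets $A_1,A_2,\dots$ of the unit sphere of
real $\ell^2$ with the following properties. Each $A_k$ is at distance zero
from the unit sphere of every infinite dimensional subspace, and
\[
 \langle|x|,|x'|\rangle\le\eps,\quad x\in A_k,\ x'\in A_l,\ k\ne l.
\]
\end{theorem*}

The absolute values are important for us. They come with the construction in
\cite{OS}, where the sets are invariant under changes of signs of the
coordinates. We will use the theorem in the following form.

\begin{lemma}\label{tags}
For every $\eps>0$ there are sets $B_1,B_2,\ldots\subset\mP$ such that each
$B_k$ meets the convex hull of every block sequence in $\mP$, and
\begin{equation}\label{orth}
 \langle\sqrt u,\sqrt v\rangle\le\eps,\quad u\in B_k,\ v\in B_l,\ k\ne l.
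\end{equation}
\end{lemma}

\begin{proof}
Take the sets $A_k$ associated with $\eps/3$. Let $B_k$ consist of those
$u\in\mP$ for which $\|\sqrt u-|x|\|_2<\eps/3$ for some $x\in A_k$. Then
\eqref{orth} holds. If $(u_m)_m$ is a block sequence in $\mP$, the vectors
$\sqrt{u_m}$ are orthonormal. Some finite sum $\sum a_m\sqrt{u_m}$ with
$\sum a_m^2=1$ is therefore at distance less than $\eps/3$ from $A_k$. Its
modulus is the square root of $\sum a_m^2u_m$, so this convex combination
belongs to $B_k$.
\end{proof}

\section{Admissible shifts - upper and lower bounds}\label{S3}

In this section we construct a bounded quasi-linear functional which is far
from linear along every block sequence. Later we will have control over the
moduli of our vectors, but their signs will be imposed on us. This explains
the next definition.

\begin{definition}
A set $\mW\subset\{w\in c_{00}:\|w\|_1=1\}$ is {\it full} if it is invariant
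under multiplication by scalars of modulus one, and if there is a block
sequence $(u_m)_m$ in $\mP$ such that every convex combination of the $u_m$
is the modulus of an element of $\mW$.
\end{definition}

\begin{proposition}\label{burst}
For every sufficiently large integer $L$ there is a $1$-quasi-linear
functional $F:c_{00}\to\K$ with the following properties.
\begin{itemize}
\item[(a)] $F(e_n)=0$ for all $n$, and $|F(y)|\le\|y\|_1\log L$ for all $y$.
\item[(b)] Every full set contains vectors $w_1\prec\dots\prec w_L$ such that
\[
 \Big|\Delta F\Big(\frac{w_1}L,\dots,\frac{w_L}L\Big)\Big|
 \ge\frac{\log L}{300}.
\]
\end{itemize}
\end{proposition}

The proof needs some preparation. Fix $L\ge4$, and take the sets $B_k$ of
Lemma \ref{tags} for $\eps=L^{-2}$. Let $\sigma$ be an injection into $\N$ of
the countable set of finite sequences of finite subsets of $\N$, the empty
sequence included. A {\it special vector} is a vector
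\begin{equation}\label{special}
 s=\sum_{i=1}^L\chi_{S_i}\sqrt{v_i},\quad\text{where}\quad
 v_1\prec\dots\prec v_L,\quad S_i\subset\supp v_i,\quad
 v_i\in B_{\sigma(S_1,\dots,S_{i-1})}.
\end{equation}
Let $K_0=\{x\in c_{00}^+:\|x\|_2\le1\}$, and let $K$ be the convex hull of
$K_0$ and the special vectors. All coordinates of elements of $K$ lie in
$[0,1]$.

\begin{definition}
Let $u\in c_{00}^+$, $u\ne0$. A function $\theta:\supp u\to\R$ is an {\it
admissible shift} for $u$ if the multiplier $e^\theta$ satisfies
$e^\theta\sqrt{u/\|u\|_1}\le x$ for some $x\in K$. We set $G(0)=0$ and
\[
 G(u)=\sup\Big\{\sum_nu(n)\theta(n):\theta\text{ is admissible for }u\Big\}.
\]
\end{definition}

Clearly $G$ is positively homogeneous.

\begin{lemma}\label{shifts}
Let $u,v\in c_{00}^+$ and $m=\|u\|_1$.
\begin{itemize}
\item[(a)] $0\le G(u)\le\frac m2\log L$, and $G(e_n)=0$ for all $n$.
\item[(b)] If $m\le1$ and $\langle s,\sqrt u\rangle\le2$ for every special
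vector $s$, then $G(u)\le1$.
\item[(c)] If $u\ne0$ and $Lu\le s^2$ for some special vector $s$, then
$G(u)\ge\frac m2\log(Lm)$.
\item[(d)] $|G(u+v)-G(u)-G(v)|\le\|u+v\|_1$.
\end{itemize}
\end{lemma}

\begin{proof}
We may suppose that $u\ne0$. The shift $\theta=0$ is admissible, so
$G(u)\ge0$. By Jensen's inequality,
$\sum u\theta\le m\log(\frac1m\sum ue^\theta)$. Hence
\begin{equation}\label{jensen}
 G(u)\le m\log\Big(\frac1{\sqrt m}\,\sup_{x\in K}\langle x,\sqrt u\rangle\Big).
\end{equation}
The elements of $K$ satisfy $\|x\|_2\le\sqrt L$ and $x(n)\le1$, which gives
(a). Under the hypotheses of (b), the supremum in \eqref{jensen} is at most
$2$, and $m\log(2/\sqrt m)\le\log2+\frac1{2e}<1$. Under those of (c), the
constant shift $\theta=\frac12\log(Lm)$ is admissible.

For (d), let $J$ be either $K$ or $K_0$, and set
$\mE_J(u)=\sup_{x\in J}\sum_nu(n)\log x(n)$, with $0\log0=0$. Jensen's
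inequality shows that for $J=K_0$ the supremum is attained at
$x=\sqrt{u/m}$. Thus $G=\mE_K-\mE_{K_0}$. If $x,x'\in J$, then $(x+x')/2$
belongs to $J$ and dominates both $x/2$ and $x'/2$. Therefore
\[
 0\le\mE_J(u)+\mE_J(v)-\mE_J(u+v)\le\|u+v\|_1\log2.
\]
Taking the difference of these quantities for $J=K$ and $J=K_0$ gives (d).
\end{proof}

\begin{proof}[Proof of Proposition \ref{burst}]
For real $y\in c_{00}$, with positive and negative parts $y^+$ and $y^-$, put
\[
 R(y)=G(y^+)-G(y^-).
\]
This functional is homogeneous over $\R$. For real $y,y'$ we have
\[
 h:=y^++y'^++(y+y')^-=y^-+y'^-+(y+y')^+,
\]
and $\|h\|_1\le\|y\|_1+\|y'\|_1$. Applying Lemma \ref{shifts}(d) twice to each
decomposition of $h$, we get $|\Delta R(y,y')|\le4(\|y\|_1+\|y'\|_1)$.

If $\K=\R$, let $R_1=R$. If $\K=\C$, first let $R_0(y)=R(\Re y)+iR(\Im y)$.
Then $R_0$ is homogeneous over $\R$, $R_0(iy)=iR_0(y)$, and
$|\Delta R_0(y,y')|\le8(\|y\|_1+\|y'\|_1)$. Writing $\lambda=a+ib$, we deduce
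that
\[
 |R_0(\lambda y)-\lambda R_0(y)|\le8(|a|+|b|)\|y\|_1\le12\|\lambda y\|_1.
\]
Choose one nonzero vector $y$ on each complex line, with the $e_n$ among the
chosen vectors, and set $R_1(\lambda y)=\lambda R_0(y)$. Then
$|R_1-R_0|\le12\|\cdot\|_1$. For either field, $R_1$ is thus
$32$-quasi-linear, and
\begin{equation}\label{realpart}
 |\Re R_1(y)-R(\Re y)|\le12\|y\|_1,\quad y\in c_{00}.
\end{equation}
By Lemma \ref{shifts}(a), $R_1(e_n)=0$ and $|R_1(y)|\le(\log L+12)\|y\|_1$.
So $F=R_1/32$ is $1$-quasi-linear and satisfies (a).

Let now $\mW$ be full. We choose $w_1\prec\dots\prec w_L$ in $\mW$ and sets
$S_1,\dots,S_L$ inductively. At step $i$, put
$k_i=\sigma(S_1,\dots,S_{i-1})$. Lemma \ref{tags}, applied to a tail of the
block sequence attached to $\mW$, gives $w_i\in\mW$ supported after the
previous vectors and such that $|w_i|\in B_{k_i}$. After multiplying $w_i$ by
a suitable fourth root of unity in $\K$, we have
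$\|(\Re w_i)^+\|_1\ge1/4$. Set
\[
 S_i=\{n:\Re w_i(n)>0\}.
\]
When all the vectors are chosen, let $w=\frac1L\sum_iw_i$.

In what follows, $s'=\sum_l\chi_{S'_l}\sqrt{v_l}$ is an arbitrary special
vector, and $k'_l=\sigma(S'_1,\dots,S'_{l-1})$. Since $\sigma$ is injective,
\begin{equation}\label{coding}
 k_i=k'_l\quad\Longrightarrow\quad i=l\ \text{ and }\ S_r=S'_r\text{ for all }r<i.
\end{equation}

We begin with the individual vectors $w_i$. By \eqref{orth} and
\eqref{coding},
\[
 \big\langle s',\sqrt{(\Re w_i)^+}\big\rangle
 \le\big\langle s',\sqrt{|w_i|}\big\rangle\le1+L\eps\le2.
\]
So Lemma \ref{shifts}(b) gives $R(\Re w_i)\le G((\Re w_i)^+)\le1$.

Next consider the positive part of $\Re w$. The vector
$s=\sum_i\chi_{S_i}\sqrt{|w_i|}$ is special, $L(\Re w)^+\le s^2$, and
$\|(\Re w)^+\|_1\ge1/4$. By Lemma \ref{shifts}(c),
\[
 G((\Re w)^+)\ge\tfrac18\log(L/4).
\]

For the negative part we have
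\[
 \big\langle s',\sqrt{(\Re w)^-}\big\rangle\le\sum_{i,l=1}^L
 \big\langle\chi_{S'_l}\sqrt{v_l},\ \chi_{\N\setminus S_i}\sqrt{|w_i|}\big\rangle.
\]
The terms with $k_i\ne k'_l$ contribute at most $L^2\eps=1$ in total. If
$k_i=k'_l$, then $i=l$, and the term vanishes unless $S_i\ne S'_i$. In that
case \eqref{coding} shows that $i$ is the first index at which the two
sequences of sets differ. So there is at most one such term, and it is at
most $1$. Lemma \ref{shifts}(b) gives $G((\Re w)^-)\le1$.

These three estimates and \eqref{realpart} yield
\[
 \Re\Big(F(w)-\frac1L\sum_{i=1}^LF(w_i)\Big)
 \ge\frac1{32}\Big(\frac18\log\frac L4-26\Big).
\]
The right hand side exceeds $\frac1{300}\log L$ when $L$ is large.
\end{proof}

\section{A quasi-norm close to a norm}\label{S4}

From now on $\gamma:[0,\infty)\to[1,\infty)$ is a fixed nondecreasing
unbounded function.

\subsection{Sparse scales}

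For $j\ge1$ choose $\tau_j>0$ with $\gamma(\tau_j)\ge2^jj!$. Set $t_0=1$.
Choose inductively integers $4\le L_1<L_2<\cdots$ to which Proposition
\ref{burst} applies, so large that the numbers
\[
 t_j=\log L_j,\qquad\delta_j=\frac{j!}{t_j}
\]
satisfy $\delta_j\max(t_{j-1},\tau_j)\le2^{-j-2}$. Then
\begin{equation}\label{scales}
 \sum_{l\ge1}\delta_l\le\frac14,\qquad
 \sum_{l<j}\delta_lt_l\le2(j-1)!,\qquad
 t_j\sum_{l>j}\delta_l\le\frac14.
\end{equation}
Moreover, the concave piecewise affine function determined by these scales
stays below $\gamma$:
\begin{equation}\label{below}
 \sum_{j\ge1}\delta_j\min(t,t_j)\le\gamma(t),\quad t\ge0.
\end{equation}
Indeed, the $j$-th term is at most $\delta_j\tau_j\le2^{-j}$ if $t<\tau_j$,
and at most $j!\le2^{-j}\gamma(t)$ otherwise.

Let $F_j$ be the functional given by Proposition \ref{burst} for $L=L_j$, and
let $Q_jy=\chi_{\{n>j\}}y$. Then $F_j\circ Q_j$ is $1$-quasi-linear, vanishes
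at every $e_n$, and is bounded by $t_j\|\cdot\|_1$. Together with Lemma
\ref{sums}(b), this gives
\begin{equation}\label{twobounds}
 |\Delta(F_j\circ Q_j)(y_1,\dots,y_n)|\le\min(3\log n,\,2t_j)\sum_i\|y_i\|_1.
\end{equation}

\subsection{Definition of the space}

Errors will be measured in the inner product norm
\[
 [v]=\Big(\sum_n4^n|v(n)|^2\Big)^{1/2},\quad v\in c_{00}.
\]
Since $\sum n^24^{-n}<1$, we have $\|v\|_1\le\sum_nn|v(n)|\le[v]$.

Choose a map $\nu:\N\to\N$ which takes every value infinitely often and
satisfies $\nu(j)\le j$. Set $f_j=2^{-\nu(j)}e_{\nu(j)}$, so that $[f_j]=1$.
For $y\in c_{00}$ define
\[
 \Omega y=\sum_{j\ge1}\delta_jF_j(Q_jy)f_j,\qquad Ty=y+\Omega y.
\]
The sum is finite. The map $\Omega$ is $\frac14$-quasi-linear with values in
$(c_{00},[\,\cdot\,])$, and it vanishes at every $e_n$. Lemma \ref{sums}(a),
applied to the vectors $v(n)e_n$, therefore gives
\begin{equation}\label{contract}
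 [\Omega v]\le\tfrac14[v],\quad v\in c_{00}.
\end{equation}
From \eqref{below} and \eqref{twobounds} we also get
\begin{equation}\label{omegasum}
 [\Delta\Omega(y_1,\dots,y_n)]\le3\gamma(\log n)\sum_i\|y_i\|_1.
\end{equation}

Because $\nu(j)\le j$, the $n$-th coordinate of $\Omega y$ depends only on
$Q_ny$, and it vanishes when $Q_ny=0$. So for $x\in c_{00}$ the equation
$Ty=x$ has exactly one solution in $c_{00}$. It is found by working downwards
from the last nonzero coordinate of $x$. Thus $T$ is a homogeneous, nonlinear
bijection of $c_{00}$, and we can define
\[
 \|x\|=\|T^{-1}x\|_1,\quad x\in c_{00}.
\]
We will often use the identity
\begin{equation}\label{identity}
 \sum_iTy_i=T\Big(\sum_iy_i\Big)-\Delta\Omega(y_1,\dots,y_n).
\end{equation}

\begin{proposition}\label{quasinorm}
For all $y,v\in c_{00}$,
\begin{equation}\label{key}
 \|Ty+v\|\le2(\|y\|_1+[v]).
\end{equation}
The functional $\|\cdot\|$ is a quasi-norm on $c_{00}$, and
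\begin{equation}\label{ineqs}
 \Big\|\sum_{i=1}^nx_i\Big\|\le8\gamma(\log n)\sum_{i=1}^n\|x_i\|,\qquad
 \E\Big\|\sum_{i=1}^n\eps_ix_i\Big\|\le6\sum_{i=1}^n\|x_i\|.
\end{equation}
\end{proposition}

\begin{proof}
Write $Ty+v=T(y+d)$ with $d\in c_{00}$. Then
$d=v-\Omega d-\Delta\Omega(y,d)$. By \eqref{contract} and the inequality
$\|d\|_1\le[d]$,
\[
 [d]\le[v]+\tfrac14[d]+\tfrac14(\|y\|_1+[d]).
\]
Hence $[d]\le2[v]+\frac12\|y\|_1$. Since $\|Ty+v\|=\|y+d\|_1$, this proves
\eqref{key}.

Now write $x_i=Ty_i$ and apply \eqref{key} to the right hand side of
\eqref{identity}. The first inequality in \eqref{ineqs} follows from
\eqref{omegasum}, and the second from Lemma \ref{sums}(c). Finally,
$\|\cdot\|$ is absolutely homogeneous and vanishes only at $0$, so the case
$n=2$ shows that it is a quasi-norm.
\end{proof}

Fix a $p$-norm $\|\cdot\|_X$ on $c_{00}$ equivalent to $\|\cdot\|$, normalized
so that $\|\cdot\|_X\le\|\cdot\|$. Let $X$ be the corresponding completion. It
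is a separable infinite dimensional quasi-Banach space.

\begin{lemma}\label{compact}
For every $M$, the set $\{v\in c_{00}:[v]\le M\}$ is totally bounded in $X$.
\end{lemma}

\begin{proof}
We have $Te_n=e_n$, so $\|e_n\|_X\le1$. If $[v]\le M$, then
$|v(n)|\le2^{-n}M$. Hence $\|Q_Nv\|_X^p\le M^p\sum_{n>N}2^{-np}$, while
$v-Q_Nv$ stays in a bounded subset of a finite dimensional space.
\end{proof}

\section{Closed subspaces}\label{S5}

We can now state the main result.

\begin{theorem}\label{main}
Let $\K=\R$ or $\C$, and let $\gamma:[0,\infty)\to[1,\infty)$ be
nondecreasing and unbounded. There is an infinite dimensional quasi-Banach
space $X$ over $\K$, satisfying \eqref{galb} for all $n$, in which every
proper closed subspace is finite dimensional.
\end{theorem}

The space is the one constructed in Section \ref{S4}. For the rest of this
section, $Y$ is a closed infinite dimensional subspace of $X$. We first show
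that $Y$ almost contains the image under $T$ of a block sequence, up to errors
which are bounded in $[\,\cdot\,]$.

\begin{lemma}\label{blocks}
There are a block sequence $(b_m)_m$ with $\|b_m\|_1=1$, and vectors
$z_m\in Y$ and $v_m\in c_{00}$, such that
\[
 \sup_m[v_m]<\infty,\qquad\sum_m\|z_m-Tb_m-v_m\|_X^p<\infty.
\]
\end{lemma}

\begin{proof}
Since $Y$ is not locally compact, it contains a bounded sequence $(x_k)_k$
with no convergent subsequence. Choose $y_k\in c_{00}$ with
$\|x_k-Ty_k\|_X\to0$. Then $(y_k)_k$ is bounded in $\ell^1$.

No subsequence of $(y_k)_k$ is Cauchy in $\ell^1$. To see this, write
\[
 Ty_k=Ty_l+\Delta\Omega(y_l,y_k-y_l)+T(y_k-y_l).
\]
The middle term stays in a totally bounded subset of $X$ by Lemma
\ref{compact}. Along a Cauchy subsequence, the last term would be uniformly
small for $k\ge l$ once $l$ is large. The corresponding vectors $Ty_k$ would
then form a totally bounded set, and $(x_k)_k$ would have a convergent
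subsequence.

After passing to a subsequence, we may thus suppose that $(y_k)_k$ converges
coordinatewise, and that $\|y_k-y_l\|_1\ge2c>0$ for $k\ne l$. The vectors
$y_{2k}-y_{2k-1}$ tend to zero coordinatewise. Along a suitable sequence of
indices $k$ we can therefore write
\[
 y_{2k}-y_{2k-1}=b_k+r_k,
\]
where the $b_k$ form a block sequence, $\|b_k\|_1\ge c$, and
$\|r_k\|_1\to0$. By \eqref{identity}, the vectors
\[
 v_k=Ty_{2k}-Ty_{2k-1}-Tb_k-Tr_k=\Delta\Omega(y_{2k-1},b_k,r_k)
\]
are bounded in $[\,\cdot\,]$. Since $\|Tr_k\|_X\le\|r_k\|_1$, we have
\[
 \|(x_{2k}-x_{2k-1})-Tb_k-v_k\|_X\to0.
\]
It remains to divide by $\|b_k\|_1$ and to pass to a further subsequence.
\end{proof}

We will need combinations of the $b_m$ whose length we do not control. Such
combinations could create large errors $\Delta\Omega$. The next lemma avoids
this by a choice of signs. The point is that $M$ depends neither on $j$ nor
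on $\eta$.

\begin{lemma}\label{full}
There is a constant $M$ with the following property. For $j\in\N$ and
$\eta>0$, let $\mW(j,\eta)$ be the set of all $w\in c_{00}$ with $\|w\|_1=1$
and $Q_jw=w$ for which there are $z\in Y$ and $v\in c_{00}$ such that
\[
 [v]\le M,\qquad\|z-Tw-v\|_X^p\le\eta.
\]
Then $\mW(j,\eta)$ is full.
\end{lemma}

\begin{proof}
We use the vectors of Lemma \ref{blocks}. Put $M=2+\sup_m[v_m]$ and
$\rho_m=z_m-Tb_m-v_m$. Since $T$ is homogeneous, $\mW(j,\eta)$ is invariant
under scalars of modulus one. Choose $m_0$ such that $Q_jb_m=b_m$ for
$m\ge m_0$ and $\sum_{m\ge m_0}\|\rho_m\|_X^p\le\eta$.

Consider a finite convex combination $u=\sum_{m\ge m_0}\lambda_m|b_m|$. By
Lemma \ref{sums}(c), there are signs $\eps_m$ such that
$D=\Delta\Omega\big((\eps_m\lambda_mb_m)_m\big)$ satisfies $[D]\le7/4$. Set
\[
 w=\sum_m\eps_m\lambda_mb_m,\qquad z=\sum_m\eps_m\lambda_mz_m,\qquad
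 v=\sum_m\eps_m\lambda_mv_m-D.
\]
Then $|w|=u$, $z\in Y$ and $[v]\le M$. By \eqref{identity},
$z-Tw-v=\sum_m\eps_m\lambda_m\rho_m$, so $\|z-Tw-v\|_X^p\le\eta$. Hence
$w\in\mW(j,\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Inequality \eqref{galb} follows from \eqref{ineqs} by density. We have to show
that $Y=X$.

Fix $j$ and write $L=L_j$. Apply Proposition \ref{burst}(b) to $F_j$ and the
full set $\mW(j,1/L)$. This gives vectors $w_1\prec\dots\prec w_L$. Let $w$ be
their average. Let $z\in Y$ and $v\in c_{00}$ be the averages of the vectors
associated with them in Lemma \ref{full}. Then $\|w\|_1=1$ and $[v]\le M$. By
\eqref{identity},
\begin{equation}\label{near}
 \|z-(Tw-D+v)\|_X\le1,\quad\text{where}\quad
 D=\Delta\Omega\Big(\frac{w_1}L,\dots,\frac{w_L}L\Big).
\end{equation}
By the definition of $\Omega$,
\[
 D=\sum_{l\ge1}\delta_l\beta_lf_l,\qquad
 \beta_l=\Delta(F_l\circ Q_l)\Big(\frac{w_1}L,\dots,\frac{w_L}L\Big).
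\]

Let us check that the term $l=j$ dominates this sum. Since $Q_jw_i=w_i$, the
choice of the $w_i$ gives
\[
 \delta_j|\beta_j|\ge\frac{\delta_jt_j}{300}=\frac{j!}{300}.
\]
By \eqref{twobounds}, we have $|\beta_l|\le2t_l$ for $l<j$, and
$|\beta_l|\le3\log L=3t_j$ for $l>j$. So by \eqref{scales}, the remainder
$D'=D-\delta_j\beta_jf_j$ satisfies
\[
 [D']\le4(j-1)!+1.
\]

Now \eqref{key} gives $\|Tw+v-D'\|_X\le2\big(2+M+4(j-1)!\big)$. Together with
\eqref{near}, this shows that
\[
 \|z+\delta_j\beta_jf_j\|_X\le C(j-1)!,
\]
where $C$ depends only on $M$ and $p$. Dividing by $\delta_j\beta_j$, we obtain
\[
 \inf_{x\in Y}\|f_j-x\|_X\le\frac{300\,C}j.
\]

Given $n$, we have $f_j=2^{-n}e_n$ for infinitely many $j$. Since $Y$ is
closed, it follows that $e_n\in Y$. So $Y$ contains $c_{00}$, and $Y=X$.
\end{proof}

\section{Optimality and applications}\label{S6}

\subsection{How close to a Banach space?}

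If a quasi-Banach space satisfies \eqref{galb} with a bounded function
$\gamma$, then the convex hull of its unit ball is bounded. The space is then
normable, and it cannot be atomic. So an atomic space satisfying \eqref{galb}
exists exactly when $\gamma$ is unbounded.

The second inequality in \eqref{ineqs} says that $X$ has Rademacher type $1$.
This cannot be improved either, since a quasi-Banach space of type $q>1$ is
normable \cite{Ka81}.

\subsection{Quotients of Orlicz and Hardy spaces}

Let $\Phi$ be a continuous, strictly increasing, concave function on
$[0,\infty)$ with $\Phi(0)=0$ and $\Phi(1)=1$. The Orlicz sequence space
$\ell_\Phi$ is the $F$-space of all sequences $\lambda$ with
$\sum_i\Phi(|\lambda_i|)<\infty$, and this sum defines its metric. If
$\Phi(t)/t$ is bounded near $0$, then $\ell_\Phi=\ell^1$.

\begin{corollary}\label{cororlicz}
If $\Phi(t)/t\to\infty$ as $t\to0$, then $\ell_\Phi$ has a quotient which is
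an atomic quasi-Banach space.
\end{corollary}

\begin{proof}
Choose integers $2\le N_0<N_1<\cdots$ such that $\Phi(t)/t\ge4^{k+1}$ for
$0<t<1/N_k$. Set $\gamma(t)=2^k$, where $k$ is the least index with
$t\le\log N_k$. Let $X$ be the corresponding atomic space, and let $(x_i)_i$
be dense in its unit ball.

Suppose that $\lambda\in c_{00}$ and $\sum\Phi(|\lambda_i|)\le1$. The support
of $\lambda$ is the union of the sets
\[
 I_k=\{i\in\supp\lambda:4^k\le\Phi(|\lambda_i|)/|\lambda_i|<4^{k+1}\},
 \quad k\ge0.
\]
We have $\sum_{i\in I_k}|\lambda_i|\le4^{-k}$, and $|\lambda_i|\ge1/N_k$ on
$I_k$. So $I_k$ has at most $N_k$ elements, and \eqref{galb} gives
$\|\sum_{i\in I_k}\lambda_ix_i\|_X\le C2^{-k}$. Summing the $p$-th powers, we
see that the map $\lambda\mapsto\sum\lambda_ix_i$ is bounded on a
neighbourhood of $0$. It therefore extends to a continuous operator from
$\ell_\Phi$ to $X$.

To see that this operator is onto, fix $\mu_k>0$ with $\mu_0=1$ and
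$\sum\Phi(\mu_k)<\infty$. If $\|x\|_X\le1$, we can choose inductively
$i_0<i_1<\cdots$ such that
$\|x-\sum_{l\le k}\mu_lx_{i_l}\|_X\le\mu_{k+1}$. Then
$x=\sum_l\mu_lx_{i_l}$ lies in the range. The open mapping theorem completes
the proof.
\end{proof}

For $\Phi(t)=t^q$ we obtain an atomic quotient of $\ell^q$, $0<q<1$. By
Kabaila's interpolation theorem \cite{Kab}, if $(\lambda_n)_n$ is a sequence
in the unit disk satisfying the Carleson condition, then the map
$f\mapsto\big((1-|\lambda_n|^2)^{1/q}f(\lambda_n)\big)_n$ sends $H^q$
continuously onto $\ell^q$. So $H^q$ has an atomic quotient as well. In terms
of the kernel of the quotient map, this reads as follows.

\begin{corollary}\label{corhardy}
Let $0<q<1$. Each of the spaces $\ell^q$ and $H^q$ contains a closed subspace
$Z$ of infinite codimension such that $Z$ has finite codimension in every
proper closed subspace containing it.
\end{corollary}

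\end{document}
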